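\documentclass[reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{ques}[thm]{Question}

\theoremstyle{remark}
\newtheorem*{org}{Organization}
\newtheorem*{nota}{Notation}

\numberwithin{thm}{section}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\id}{id}

\title{Busemann, MCP, and CAT(0)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every locally compact, finite-dimensional, locally Busemann space without branching geodesics is a manifold with boundary and is affinely equivalent to a locally CAT($0$) space.
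Its interior carries a continuous Finsler metric whose tangent norms are all isometric.
This applies to all locally Busemann spaces with the measure contraction property (MCP), and we remove the non-collapsing assumption from the structure theorems of Fujioka--Tashiro.
It also gives a non-smooth version of the rigidity theorem of Ivanov--Lytchak.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A complete geodesic space is called a \textit{Busemann space} if the distance between any two constant-speed geodesics is a convex function of time.
This notion of non-positive curvature covers both CAT($0$) spaces and strictly convex Banach spaces.
The \textit{measure contraction property} MCP($K,N$) is a weak lower Ricci curvature bound, which likewise allows Finsler geometry.
The definitions are recalled in Section \ref{sec:pre}.

Fujioka--Tashiro \cite{FT} studied spaces that satisfy both conditions locally.
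In the \textit{non-collapsed} case, where the reference measure is the $N$-dimensional Hausdorff measure, they proved that such a space is a topological manifold with boundary whose interior is locally almost isometric to a normed space \cite[Theorems 1.5, 1.7]{FT}.
They asked whether these results hold for an arbitrary measure, whether the interior has a Finsler metric, and whether this metric is Berwald \cite[Section 8]{FT}.

We answer these questions affirmatively.
For all but the almost isometry, the measure is needed only to know that the space is locally compact, finite-dimensional, and non-branching.

\subsection{Main results}

Two length metrics on a topological space are \textit{affinely equivalent} if they have the same constant-speed local geodesics.
A smooth Finsler metric is Berwald exactly when it is affinely equivalent to a Riemannian metric \cite{Sz81}.
Our main theorem establishes this property without any smoothness assumption.

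\begin{thm}\label{thm:main}
Let $(X,d)$ be a locally compact, non-branching, locally Busemann space of finite topological dimension $n\ge1$.
\begin{enumerate}
\item $X$ is a topological $n$-manifold with boundary, and its interior is convex.
\item The tangent cones at the interior points are all isometric to one strictly convex normed space $V$ of dimension $n$.
\item There is a locally {\rm CAT($0$)} length metric $D$ on $X$ that is affinely equivalent to $d$ and satisfies $d\le D\le\sqrt n\,d$.
If $(X,d)$ is a Busemann space, then $(X,D)$ is {\rm CAT($0$)}.
\item The interior has a $C^1$ atlas in which $d$ is induced by a continuous Finsler metric and $D$ by a continuous Riemannian metric.
\end{enumerate}
\end{thm}

\noindent The metric $D$ is explicit.
For nearby interior points $x,y$, the distance $D(x,y)$ is the length of $\log_xy$ in the Euclidean norm defined by the John ellipsoid of the tangent cone at $x$.

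\begin{rem}
Neither geodesic completeness nor differentiability of the tangent norms is assumed.
The non-branching assumption cannot be dropped from (1), as a tripod shows, nor from (3), by the examples in \cite[Section 6]{IL19}.
The Hilbert cube, as a compact convex subset of $\ell^2$, shows that (1) needs finite dimension.
\end{rem}

In the presence of MCP we obtain the following.
It extends \cite[Theorems 1.5, 1.7]{FT} to arbitrary measures, with a stronger conclusion.

\begin{thm}\label{thm:mcp}
Let $(X,d)$ be a locally Busemann space, not a point, that satisfies local {\rm MCP($K,N$)} for some measure $m$, where $K\le0$ and $N\ge1$.
Then Theorem \ref{thm:main} applies to $X$, with $n\le N$.
Moreover:
\begin{enumerate}
\item The interior has full measure and coincides with the set of $n$-regular points.
\item $(X,D,m)$ satisfies local {\rm MCP($K,N$)}.
\item For every interior point $q$ there are $R,C>0$ such that
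\[(1-Cr)\,d(x,y)\le\|\log_px-\log_py\|\le d(x,y)\]
for all $p\in B(q,R)$, $0<r\le R$, and $x,y\in B(p,r)$.
\item On the interior, $m=\rho\Hcal^n$ for a positive locally Lipschitz function $\rho$.
\end{enumerate}
\end{thm}

\noindent Here a point is \textit{$n$-regular} if its Gromov--Hausdorff tangent cone is unique and is a strictly convex normed space of dimension $n$.
Theorem \ref{thm:mcp} settles Problems 8.1 and 8.4 and Questions 8.2 and 8.5 of \cite{FT}.
The remaining Question 8.3, on Busemann concavity, has a negative answer (Example \ref{ex:conc}).

The proof also shows that a tangent norm with few symmetries forces flatness.

\begin{cor}\label{cor:flat}
Let $X$ and $V$ be as in Theorem \ref{thm:main}.
If $V$ has only finitely many linear isometries, then $X$ is locally isometric to convex subsets of $V$.
If $V$ is Euclidean, then $(X,d)$ is locally {\rm CAT($0$)}.
For $n=2$, one of these two cases always occurs.
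\end{cor}

\subsection{Related results and concepts}

\subsubsection*{Ivanov--Lytchak's work}
Ivanov--Lytchak \cite{IL19} proved that a smooth Finsler manifold is locally Busemann if and only if it is affinely equivalent to a Riemannian manifold of non-positive curvature.
Their proof uses Jacobi fields and the linear parallel transport, and depends on smoothness.
They asked whether a general Busemann space has a naturally related CAT($0$) space \cite[Question 1]{IL19}.
Theorem \ref{thm:main} answers this for locally compact, finite-dimensional, non-branching spaces.
Corollary \ref{cor:flat} is the non-smooth form of their corollary for surfaces.

\subsubsection*{Andreev's and Fujioka--Gu's work}
A locally compact, non-branching, locally Busemann space in which geodesics extend is a G-space in the sense of Busemann.
Andreev \cite{An14,An17} proved that it is a manifold with normed tangent cones, and we use this result.
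In particular, Theorem \ref{thm:main} applies to all these G-spaces.
Fujioka--Gu \cite{FG26a} constructed a continuous Finsler metric on them under the additional assumption that distance functions are differentiable along geodesics (their theorem covers the wider class of semiconvex G-spaces).
In \cite{FG25,FG26b} they developed a structure theory, including bi-Lipschitz charts, for geodesically complete Busemann spaces that may branch.
To our knowledge, parts (2) and (3) of Theorem \ref{thm:main} are new even for G-spaces.

\subsubsection*{CAT spaces}
The manifold structure of CAT spaces with a curvature-dimension condition is due to Kapovitch--Ketterer \cite{KK20} and Kapovitch--Kell--Ketterer \cite{KKK22}.
Lytchak--Schroeder \cite{LS07} found inner points in finite-dimensional CAT spaces by using Kleiner's dimension theory.
In \cite{FT}, the lack of such a theory for Busemann spaces was the reason for the non-collapsing assumption.
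The $C^1$ structure of CAT G-spaces is due to Berestovskii \cite{Be02}.

\subsection{Outline of the proofs}

We find inner points by cohomological dimension theory.
The contraction maps are embeddings, so they carry a point supporting top-dimensional cohomology to other such points.
These points fill the interior (Theorem \ref{thm:top}).

The rest follows the broad plan of \cite{IL19}: compare the tangent norms along a geodesic, then show that a canonical Riemannian metric has the same geodesics, and finally determine the sign of its curvature from eigenvalues.
The first two steps need different proofs here.
For the first, we show that the logarithmic maps along a fine subdivision of a generic geodesic lose almost no volume in total (Proposition \ref{prop:trans}).

The second step is a Gauss lemma for the John metric (Proposition \ref{prop:gauss}).
The difficulty is that we cannot exclude that $d\log_y$ is singular on a set of positive measure, so a Jacobi field argument is not available.
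Instead we use the isometry group $G$ of the tangent norm.
Busemann convexity forces certain $G$-invariant functions of $\log_y$ to increase at the largest possible rate, which determines their differentials.
Strict convexity shows that there are enough such functions.

By the Gauss lemma, $d_y\log_x$ and $d_x\log_y$ are adjoint to each other.
Their product is symmetric and contracts the original norm, so it also contracts the Euclidean one.
This gives the CAT($0$) inequality.

\begin{org}
Sections \ref{sec:pre} and \ref{sec:fact} contain definitions and known results.
Section \ref{sec:top} treats the topology.
We compare tangent cones in Section \ref{sec:tang} and prove the Gauss lemma in Section \ref{sec:gauss}.
Theorem \ref{thm:main} and Corollary \ref{cor:flat} are proved in Section \ref{sec:cat}, and Theorem \ref{thm:mcp} in Section \ref{sec:mcp}.
Section \ref{sec:prob} lists two open questions.
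\end{org}

\section{Preliminaries}\label{sec:pre}

\begin{nota}
We write $B(p,r)$ and $\bar B(p,r)$ for open and closed balls, and $\Hcal^n$ for the Hausdorff measure of $d$.
The letters $C,c$ denote positive constants that may change from line to line.
\end{nota}

\subsection{Busemann spaces}

A \textit{geodesic} is a shortest path with constant speed.
In a Busemann space, the geodesic $xy$ between two points is unique and depends continuously on them, balls are convex, and local geodesics are geodesics.
A complete geodesic space is \textit{locally Busemann} if each point has a neighborhood that is a Busemann space.
It is \textit{non-branching} if two geodesics on the same interval coincide whenever they coincide on a subinterval of positive length.

For a point $z$ of a Busemann space and $t\in[0,1]$, let $\Phi^z_t(x)$ be the point of $zx$ at distance $td(z,x)$ from $z$.
The \textit{contraction map} $\Phi_t^z$ is $t$-Lipschitz.
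In a non-branching space it is injective for $t>0$.

\subsection{Measure contraction property}

Let $m$ be a locally finite Borel measure of full support on a separable Busemann space, and let $K\le0$, $N\ge1$.
The condition MCP($K,N$) of \cite{Oh07} means that
\begin{equation}\label{eq:mcp}
m(\Phi_t^z(A))\ge\int_At\left(\frac{\sinh(t\kappa d(z,x))}{\sinh(\kappa d(z,x))}\right)^{N-1}dm(x),\qquad\kappa=\sqrt{\frac{-K}{N-1}},
\end{equation}
for all $z$, $t$, and measurable $A$.
The integrand is $t^N$ if $K=0$ or $N=1$.
\textit{Local} MCP($K,N$) means that this holds on some convex neighborhood of each point.

\subsection{Normed spaces}

Let $F=\|\cdot\|$ be a strictly convex norm on an $n$-dimensional space.
We denote by $F'(v;w)$ its one-sided derivative at $v$ in the direction $w$.
A vector $v\ne0$ is \textit{smooth} if $F$ is differentiable at $v$, and then $\lambda_v$ denotes the differential.
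Almost every vector is smooth.
For a smooth unit vector $u$ we will often use the following.
\begin{equation}\label{eq:dual}
\begin{gathered}
\text{If $\|w\|\le1$ and $\lambda_u(w)\ge1$, then $w=u$.}\\
\text{If $\|\mu\|\le1$ and $\mu(u)\ge1$ for a covector $\mu$, then $\mu=\lambda_u$.}
\end{gathered}
\end{equation}

The \textit{John ellipsoid} is the unique ellipsoid of largest volume in the unit ball \cite{Jo48}.
It defines a Euclidean norm $|\cdot|$, with inner product $\langle\cdot,\cdot\rangle$, such that
\[\|w\|\le|w|\le\sqrt n\,\|w\|.\]
By uniqueness, $|\cdot|$ depends continuously on $F$ and is preserved by linear isometries.

\section{Facts}\label{sec:fact}

\subsection{Facts on Busemann}

The tangent cone $T_p$ of a Busemann space consists of the germs of geodesics starting at $p$, with the distance $\lim_{t\to0}d(\gamma(t),\eta(t))/t$.
Germs at distance zero are identified.
The class of $\gamma$ is written $\gamma'(0)$, and $\log_px=\gamma'(0)$ for the geodesic $\gamma:[0,1]\to X$ from $p$ to $x$.
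The map $\log_p$ is $1$-Lipschitz by Busemann convexity.

\begin{thm}[{\cite{An14,An17}; see \cite[Section 2.5, Theorem 3.1, Remark 3.3]{FT}}]\label{thm:and}
Let $Y$ be a compact non-branching Busemann space, and let $M\subset Y$ be an open set such that every geodesic ending in $M$ extends beyond its endpoint.
Then for $p\in M$, the cone $T_p$ is a finite-dimensional strictly convex normed space with apex $0$, and it is the unique Gromov--Hausdorff tangent cone at $p$.
The map $\log_p:Y\to T_p$ is a topological embedding whose image is a neighborhood of $0$.
\end{thm}

\noindent Let $\exp_p$ be the inverse of $\log_p$.
The geodesics through $p$ are the curves $t\mapsto\exp_p(tw)$.
By monotonicity and Dini's theorem,
\begin{equation}\label{eq:dini}
t^{-1}d(\exp_ptw,\exp_ptw')\to\|w-w'\|\quad(t\downarrow0)
\end{equation}
uniformly for $w,w'$ in bounded sets.

\subsection{Facts on Busemann with MCP}

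\begin{prop}\label{prop:ft}
Let $X$ be a locally Busemann space with local {\rm MCP($K,N$)}.
\begin{enumerate}
\item $X$ is locally compact, and its Hausdorff dimension is at most $N$ \cite{Oh07}.
\item $X$ is non-branching \cite[Proposition 6.9]{KK20}, \cite[Proposition 3.8]{FT}.
\item If some point has a neighborhood homeomorphic to $\R^n$, then the set of such points has full measure and equals the set of $n$-regular points \cite[Corollary 5.11]{FT}.
\end{enumerate}
\end{prop}

\subsection{Classical facts}

Besides Rademacher's theorem, the area formula, invariance of domain, and the Mazur--Ulam theorem, we use the following results.

\begin{enumerate}
\item[(a)] Let $Y$ be a compact metric space of topological dimension $n<\infty$.
For open $W\subset Y$ put $H_c^k(W)=\check H^k(Y,Y\setminus W;\mathbb Z)$.
Then $H_c^{n+1}(W)=0$ for all $W$, and $H^n_c(W)\ne0$ for some $W$ (Alexandroff; see \cite[Chapter VIII]{HW}).
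\item[(b)] Let $f$ be a Lipschitz map from an open subset of $\R^n$ to a metric space.
At almost every $a$ there is a seminorm $\nu$ such that $d(f(b),f(b'))=\nu(b-b')+o(|b-a|+|b'-a|)$ (Kirchheim \cite{Ki94}).
\item[(c)] A convex function on $\R^n$ has a second-order Taylor expansion almost everywhere (Alexandrov; see \cite{EG}).
\item[(d)] Let $G$ be a compact linear group.
Almost every vector $u$ is \textit{principal}, which means that each stabilizer $G_v$ contains a conjugate of $G_u$ \cite[Chapter IV]{Br72}.
In that case $G_v\subset G_u$ implies $G_v=G_u$.
\item[(e)] Compact linear groups are real algebraic \cite{OV}.
Sets defined by first-order formulas in semi-algebraic data are semi-algebraic.
Outside a semi-algebraic subset of lower dimension, a semi-algebraic set is a $C^1$ submanifold on which a given semi-algebraic map is continuous \cite{BCR}.
\end{enumerate}

\section{Topological regularity}\label{sec:top}

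From here until Theorem \ref{thm:cat}, $Y$ is a compact non-branching Busemann space of finite topological dimension $n\ge1$.

\begin{thm}\label{thm:top}
There is an open dense set $M\subset Y$ with the following properties.
\begin{enumerate}
\item If $p\in M$ and $z\in Y$, then $pz\setminus\{z\}\subset M$.
\item Every geodesic ending in $M$ extends beyond its endpoint.
\item $Y$ is homeomorphic to a closed $n$-ball, with $M$ corresponding to the open ball.
\end{enumerate}
\end{thm}

\begin{proof}
Let $M$ be the set of points $p$ with an open neighborhood $W$ such that
\begin{equation}\label{eq:ess}
H^n_c(U)\to H^n_c(W)\text{ is non-zero for every open $U$ with $p\in U\subset W$.}
\end{equation}

\textit{Step 1: $M$ is nonempty.}
By (a) there is an open $W$ with $H^n_c(W)\neq0$.
Since supports are compact, $H^n_c(W')\to H^n_c(W)$ is non-zero for some open $W'$ whose closure lies in $W$.
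Write $W'$ as a finite union of open sets $U_i$ of diameter less than $1/j$.
As $H^{n+1}_c$ vanishes, the Mayer--Vietoris sequence shows that $\bigoplus_iH^n_c(U_i)\to H^n_c(W')$ is onto.
Hence $H^n_c(U_i)\to H^n_c(W)$ is non-zero for some $i$.
As $j\to\infty$, these sets accumulate at a point $p\in W$, and this point satisfies \eqref{eq:ess}.

\textit{Step 2: proof of {\rm(1)}.}
Let $p$ and $W$ satisfy \eqref{eq:ess}, and let $\Phi=\Phi^z_t$ with $t>0$.
This is an embedding with closed image $Y'$.
Choose an open $W'$ with $W'\cap Y'=\Phi(W)$, and let $U'\subset W'$ be an open neighborhood of $\Phi(p)$.
The restriction $H^n_c(U')\to H^n_c(U'\cap Y')$ is onto because $H^{n+1}_c(U'\setminus Y')=0$.
The map $H^n_c(U'\cap Y')\to H^n_c(W'\cap Y')$ is non-zero by \eqref{eq:ess}.
Their composition factors through $H^n_c(U')\to H^n_c(W')$, which is therefore non-zero.
Thus $\Phi(p)\in M$.
This proves (1), and also that $M$ is dense.

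\textit{Step 3: proof of {\rm(2)}.}
This is a variant of the argument of \cite[Theorem 1.5]{LS07}.
Let $p$ and $W$ satisfy \eqref{eq:ess}, with $B(p,2\epsilon)\subset W$.
We claim that every geodesic $zp$ with $z\ne p$ extends by length $\epsilon$ beyond $p$.
Let $\Psi_s:Y\to Y$ move each point $y$ towards $z$ by the distance $\min\{s,d(y,z)\}$.
If the claim fails, then the compact set $\Psi_\epsilon(Y)$ misses an open neighborhood $U\subset B(p,\epsilon)$ of $p$.
The maps $\Psi_s$, $0\le s\le\epsilon$, form a homotopy of maps of pairs $(Y,Y\setminus W)\to(Y,Y\setminus U)$.
It joins the inclusion to a map with image in $Y\setminus U$.
Hence $H_c^n(U)\to H_c^n(W)$ is zero, contrary to \eqref{eq:ess}.

\textit{Step 4: $M$ is open.}
With $p,\epsilon$ as in Step 3, let $0<d(p,y)<\epsilon$.
Extend $yp$ beyond $p$ to a point $q$, and then extend $qp$ by length $\epsilon$ beyond $p$ to a point $y'$.
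Since geodesics do not branch, $y\in py'\setminus\{y'\}$.
So $y\in M$ by (1).

\textit{Step 5: proof of {\rm(3)}} (cf.\ \cite[Theorem 4.3]{KKK22}).
Theorem \ref{thm:and} now applies.
For $p\in M$, the space $Y$ embeds into $T_p$ with nonempty interior, so $\dim T_p=n$ and $M$ is an $n$-manifold.
By invariance of domain, $\log_p(M)$ is open.
The compact star-shaped set $Q=\log_p(Y)$ satisfies $tQ\subset\log_p(M)$ for $0\le t<1$, by (1).
Hence its radial function is positive and continuous, and $Q$ is homeomorphic to a closed ball.
By (2), no endpoint of a maximal radial segment belongs to $\log_p(M)$.
\end{proof}

\section{Isometry of tangent cones}\label{sec:tang}

Let $M$ be as in Theorem \ref{thm:top}.
It is convex, and geodesics extend until they leave it.
Each $T_p$, $p\in M$, has its norm $\|\cdot\|$ and its John norm $|\cdot|$.
For $x,y\in M$ put
\[D(x,y):=|\log_xy|.\]
Then $d\le D\le\sqrt n\,d$.
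We do not know yet that $D$ is symmetric or satisfies the triangle inequality.

\subsection{Charts}

\begin{lem}\label{lem:fv}
For $p\in M$, $z\in Y\setminus\{p\}$, and $w\in T_p$, the right derivative of $t\mapsto d(z,\exp_ptw)$ at $0$ is $F'(-\log_pz;w)$.
\end{lem}

\begin{proof}
We have $d(z,\exp_ptw)\ge\|-\log_pz+tw\|$, with equality at $t=0$.
This gives one inequality.
Let $\xi=\log_pz/d(p,z)$ and $R>0$.
The triangle inequality through $\exp_p(Rt\xi)$ and \eqref{eq:dini} give
\[d(z,\exp_ptw)-d(z,p)\le t(\|-R\xi+w\|-R)+o(t).\]
Letting $R\to\infty$ gives the other.
\end{proof}

We call a map $f$ from $M$ to a finite-dimensional normed space \textit{differentiable} at $p$ if $f\circ\exp_p$ is differentiable at $0$, and write $d_pf$ for the differential.
If $f$ is $L$-Lipschitz, then $\|d_pf\|\le L$.
By \eqref{eq:dini}, a Lipschitz map is differentiable at $p$ as soon as its derivatives along the geodesics from $p$ exist and are linear in the velocity.

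The next lemma uses distance coordinates, as in \cite{LN19,FG25}.
The compactness argument for norms is that of \cite[Lemma 5.3]{FT}.

\begin{lem}\label{lem:chart}
For every $q\in M$ there is a Lipschitz map $\psi:Y\to T_q$ with $\psi(q)=0$ and $d_q\psi=\id$ such that the following hold.
\begin{enumerate}
\item As distinct points $x,y$ tend to $q$,
\[\frac{\|\psi(x)-\psi(y)\|}{d(x,y)}\to1,\qquad\frac{|\psi(x)-\psi(y)|}{D(x,y)}\to1.\]
In particular, $\psi$ is a bi-Lipschitz chart near $q$.
\item If $p_k\to q$, then along a subsequence there are linear isomorphisms $L_k:T_{p_k}\to T_q$ with $\|L_k\|,\|L_k^{-1}\|\to1$ such that $L_k\log_{p_k}x_k\to\log_qx$ whenever $x_k\to x$ in $Y$.
\item At $\Hcal^n$-almost every point near $q$, the map $\psi$ is differentiable with invertible differential.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $z_1,\dots,z_n$ such that the vectors $-\log_qz_i$ are smooth and the corresponding covectors $\lambda_i$ form a basis of $T_q^*$.
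Define $\psi$ by $\lambda_i(\psi(x))=d(z_i,x)-d(z_i,q)$.
By Lemma \ref{lem:fv}, $d_q\psi=\id$.

Suppose geodesics $\gamma_k:[-\tau,\tau]\to Y$ converge to $\gamma$, with $\gamma(0)=q$.
The convex functions $d(z_i,\gamma_k(\cdot))$ converge to a function that is differentiable at $0$.
Therefore
\begin{equation}\label{eq:strict}
\frac{\psi(\gamma_k(t_k))-\psi(\gamma_k(0))}{t_k}\to\gamma'(0)\quad\text{whenever }t_k\downarrow0.
\end{equation}
Let $x_k\neq y_k$ tend to $q$.
Choose unit-speed geodesics $\gamma_k$ on a fixed interval $[-\tau,\tau]$ with $\gamma_k(0)=x_k$ and $\gamma_k(t_k)=y_k$, and pass to a convergent subsequence.
Then \eqref{eq:strict} gives the first limit in (1).

For $p$ near $q$ and $w\in T_p$, let $\beta_p(w)$ be the right derivative of $\psi(\exp_ptw)$ at $0$.
By the first limit and \eqref{eq:dini}, $\beta_p:T_p\to T_q$ is bi-Lipschitz, with constant tending to $1$ as $p\to q$.
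It fixes $0$, and it is onto by invariance of domain.
Identify the spaces $(T_{p_k},|\cdot|)$ with Euclidean $\R^n$.
Along a subsequence their norms $\|\cdot\|$ converge to a norm, and $\beta_{p_k}$ converges locally uniformly to an isometry from this norm onto $T_q$.
The limit is linear by the Mazur--Ulam theorem, and we take it as $L_k$.
If $x_k\to x$, extend the geodesics $p_kx_k$ slightly beyond $p_k$.
Then \eqref{eq:strict} gives $\beta_{p_k}(\log_{p_k}x_k)\to\log_qx$.
This proves (2).

For the unit-speed geodesics above, (2) and the continuity of the John norm give $D(x_k,y_k)/t_k=|\gamma_k'(0)|\to|\gamma'(0)|$.
With \eqref{eq:strict}, this proves the second limit in (1).

Finally, apply (b) to $\psi^{-1}$.
For almost every $p$ we obtain a norm $\nu$ on $T_q$ such that $\beta_p:T_p\to(T_q,\nu)$ is a surjective isometry, by \eqref{eq:dini}.
Hence $\beta_p$ is linear, which proves (3).
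\end{proof}

From now on, ``almost every'' point of $M$ refers to $\Hcal^n$.
By (3) and Rademacher's theorem, every Lipschitz map from $M$ to a finite-dimensional normed space is differentiable almost everywhere.
By (2), the function $(x,y,y')\mapsto|\log_xy-\log_xy'|$ is continuous on $M^3$.

\subsection{Transport along geodesics}

The following inequality is a quantitative form of the parallelogram argument in \cite[Proposition 4.3]{FT}.

\begin{lem}\label{lem:key}
Let $\gamma,\zeta:[a,b]\to M$ be geodesics, $x=\gamma(a)$, and $f(t)=d(\gamma(t),\zeta(t))$.
Then
\[\|\log_x\gamma(b)-\log_x\zeta(b)\|\ge f(a)+(b-a)f'(a+).\]
\end{lem}

\begin{proof}
Let $\eta:[a,b]\to M$ be the geodesic from $x$ to $\zeta(b)$, and put $t=a+s(b-a)$.
Busemann convexity gives $d(\eta(t),\zeta(t))\le(1-s)f(a)$.
Hence $d(\gamma(t),\eta(t))\ge f(t)-f(a)+sf(a)$.
Divide by $s$ and let $s\downarrow0$.
\end{proof}

\begin{prop}\label{prop:trans}
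For any $x,y\in M$ there is a linear isometry $P:T_x\to T_y$ with $P\log_xy=-\log_yx$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:chart}(2), the set of pairs with this property is closed in $M\times M$.
So it suffices to treat a dense set of pairs.

\textit{Step 1: generic geodesics.}
Fix $z\in M$.
Consider the set of points where $\log_z$ is not differentiable or has singular differential.
By the area formula, its image under $\log_z$ is a null set.
Hence almost every $v\in\log_z(M)$ has the following properties.
The vector $v$ is smooth, and $\log_z$ has an invertible differential at $\gamma(t):=\exp_z(tv)$ for all $t$ in a set $I\subset(0,1]$ that has full measure and contains $1$.
Fix such a $v$, and $a<b<1$ in $I$.
The pairs $(\gamma(a),\gamma(b))$ obtained in this way are dense, and we prove the claim for them.
Constants below depend only on $\gamma,a,b$.

For $t\in I$ the function $d(z,\cdot)=\|\log_z\cdot\|$ is differentiable at $\gamma(t)$.
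By Lemma \ref{lem:fv}, $\gamma'(t)$ is smooth, and we write $\lambda_t=\lambda_{\gamma'(t)}$.
Put $J_t=t\,(d_{\gamma(t)}\log_z)^{-1}:T_z\to T_{\gamma(t)}$.
For $w\in T_z$, the geodesics $\zeta_\epsilon(t)=\exp_z(t(v+\epsilon w))$ satisfy
\begin{equation}\label{eq:jac}
\log_{\gamma(t)}\zeta_\epsilon(t)=\epsilon J_tw+o(\epsilon).
\end{equation}
So $f_w(t):=\|J_tw\|$ is the limit of $d(\gamma(t),\zeta_\epsilon(t))/\epsilon$.
It is therefore convex on $I\cup\{0\}$, with $f_w(0)=0$.
In particular $f_w(t)\le tf_w(1)\le C\|w\|$.
Also $f_w(t)\ge t\|w\|$, since $\log_z$ is $1$-Lipschitz.

Take a partition $a=t_0<\dots<t_k=b$ by points of $I$, with small mesh $\tau$, and put $t_{-1}=0$.
Let $s_i(w)$ be the difference quotient of $f_w$ on $[t_{i-1},t_i]$, and let
\[\delta_i(w)=(t_i-t_{i-1})(s_i(w)-s_{i-1}(w))\ge0\qquad(1\le i\le k).\]
We have $s_0(w)\ge0$ and $s_k(w)\le f_w(1)/(1-b)$.
Thus
\begin{equation}\label{eq:sum}
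\sum_i\delta_i(w)\le C\tau\|w\|.
\end{equation}

\textit{Step 2: one subinterval.}
Fix $i$, and write $x=\gamma(t_{i-1})$, $y=\gamma(t_i)$, $J=J_{t_i}$.
Define
\[S_\epsilon(\xi)=\epsilon^{-1}\bigl(\log_x\exp_y(\epsilon\xi)-\log_xy\bigr),\qquad\xi\in T_y.\]
By \eqref{eq:dini}, along some sequence $\epsilon\to0$ these maps converge locally uniformly to a $1$-Lipschitz map $S:T_y\to T_x$ with $S(0)=0$.
Differentiating $d(x,\cdot)=\|\log_x\cdot\|$ at $y$ and using Lemma \ref{lem:fv}, we get
\begin{equation}\label{eq:lam}
\lambda_{t_{i-1}}\circ S=\lambda_{t_i}.
\end{equation}
Apply Lemma \ref{lem:key} to $\gamma$ and $\zeta_\epsilon$ on $[t_{i-1},t_i]$, and bound the right derivative from below by the difference quotient on $[t_{i-2},t_{i-1}]$.
After dividing by $\epsilon$ and using \eqref{eq:jac}, we obtain
\begin{equation}\label{eq:low}
\|S(Jw)\|\ge f_w(t_{i-1})+(t_i-t_{i-1})s_{i-1}(w)=\|Jw\|-\delta_i(w).
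\end{equation}

For small $\tau$, \eqref{eq:sum} gives $\delta_i(w)\le\|Jw\|/2$, so $\|S(\xi)\|\ge\|\xi\|/2$.
It follows that $S$ is onto.
Indeed, given $R$, for small $\epsilon$ the map $S_\epsilon$ is an open embedding near $\bar B(0,3R)$, fixes $0$, and sends the boundary of this ball outside $B(0,R)$.
So $S_\epsilon(\bar B(0,3R))\supset B(0,R)$, and this passes to the limit.

Normalize the volume of each tangent space so that its unit ball has volume $1$, and compute Jacobians accordingly.
By \eqref{eq:low} and surjectivity, the image under $S$ of
\[\Omega=\{Jw\mid\|Jw\|-\delta_i(w)\le1\}\]
contains the unit ball.
Since $\delta_i$ is positively homogeneous, polar coordinates give
\[\vol\Omega=\int_{\|Jw\|\le1}\left(1-\frac{\delta_i(w)}{\|Jw\|}\right)^{-n}d\vol(Jw)\le1+C\bar\delta_i,\qquad\bar\delta_i:=\int_{\|w\|\le1}\frac{\delta_i(w)}{\|w\|}\,dw.\]
By the area formula, $S$ has a point of differentiability at which its differential $A_i$ satisfies $\Jac A_i\ge(1+C\bar\delta_i)^{-1}$.
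Moreover $\|A_i\|\le1$, and $\lambda_{t_{i-1}}A_i=\lambda_{t_i}$ by \eqref{eq:lam}.

\textit{Step 3: composition.}
The map $A=A_1\cdots A_k:T_{\gamma(b)}\to T_{\gamma(a)}$ satisfies $\|A\|\le1$ and $\lambda_aA=\lambda_b$.
By \eqref{eq:sum}, $\Jac A\ge e^{-C\tau}$.
Let $\tau\to0$.
A subsequential limit $A_\infty$ maps the unit ball into the unit ball and preserves volume, so it is an isometry.
From $\lambda_aA_\infty=\lambda_b$ and \eqref{eq:dual} we get $A_\infty\gamma'(b)=\gamma'(a)$.
Take $P=A_\infty^{-1}$.
\end{proof}

Since $P$ preserves the John norm, $D$ is symmetric and $|\gamma'|$ is constant along every geodesic $\gamma$ in $M$.
Thus
\begin{equation}\label{eq:aff}
D(\gamma(s),\gamma(t))=|s-t|\,|\gamma'|.
\end{equation}
Moreover, $D$ is Lipschitz in its second variable, and hence in both.

\section{The Gauss lemma}\label{sec:gauss}

Throughout this section we fix $y\in M$ and write $V=T_y$.
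Let $G$ be the group of linear isometries of $V$, and $\g$ its Lie algebra.
For $p\in M\setminus\{y\}$ we put $v=\log_yp$, and choose an isometry $P:V\to T_p$ with $Pv=-\log_py$.
If $\log_y$ is differentiable at $p$, we also put
\[B=(d_p\log_y)P:V\to V,\qquad\text{so that }\|B\|\le1.\]

\begin{prop}\label{prop:gauss}
For almost every $p$, the image of $B-\id$ is contained in $\g v$.
Consequently,
\begin{equation}\label{eq:gauss}
d_p\left(\tfrac12D(y,\cdot)^2\right)=-\langle\log_py,\cdot\,\rangle.
\end{equation}
\end{prop}

\subsection{Invariant functions}

For a smooth unit vector $u\in V$ define
\[h_u(v)=\max_{u'\in Gu}\lambda_{u'}(v)=\max_{k\in G}\lambda_u(kv).\]
This function is convex, $1$-Lipschitz, and $G$-invariant.
We call $u'\in Gu$ a \textit{maximizer} for $v$ if it attains the first maximum.
Then $\lambda_{u'}$ vanishes on $\g v$.
If the maximizer is unique, $h_u$ is differentiable at $v$ with differential $\lambda_{u'}$.

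\begin{lem}\label{lem:max}
Suppose that $\log_y$ and $\varphi=h_u\circ\log_y$ are differentiable at $p\ne y$.
Then the maximizer $u'\in Gu$ for $v$ is unique, and
\[\lambda_{u'}B=\lambda_{u'},\qquad Bu'=u'.\]
\end{lem}

\begin{proof}
Let $u'$ be any maximizer.
Put $\eta(s)=\exp_p(sPu')$ and $x=\eta(s)$, where $s>0$ is small.
We claim that
\begin{equation}\label{eq:rate}
\varphi(x)\ge\varphi(p)+s.
\end{equation}
By Proposition \ref{prop:trans}, $\eta'(s)$ is the image of $u'$ under a linear isometry $V\to T_x$, and in particular it is smooth.
Likewise $-\log_xy$ is the image of $\log_yx$ under such an isometry.
The two isometries differ by an element of $G$.
Hence
\[\lambda_{\eta'(s)}(-\log_xy)\le\varphi(x),\qquad\lambda_{\eta'(0)}(-\log_py)=\lambda_{u'}(v)=\varphi(p).\]
Consider the convex function
\[f(t)=d\bigl(\exp_p(t\log_py),\exp_x(t\log_xy)\bigr),\]
which is defined for $t\in[0,1]$ and for small negative $t$.
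As $f(0)=s$ and $f(1)=0$, we have $f(-t)\ge(1+t)s$ for small $t>0$.
On the other hand, apply the triangle inequality through the midpoint $o$ of $px$, and Lemma \ref{lem:fv} to $d(o,\cdot)$ at $p$ and at $x$.
This gives
\begin{align*}
f(-t)&\le s+t\bigl(\lambda_{\eta'(s)}(-\log_xy)-\lambda_{\eta'(0)}(-\log_py)\bigr)+o(t)\\
&\le s+t(\varphi(x)-\varphi(p))+o(t).
\end{align*}
The two estimates prove \eqref{eq:rate}.

The covector $(d_p\varphi)P$ has norm at most $1$, and by \eqref{eq:rate} its value at $u'$ is at least $1$.
By \eqref{eq:dual} it equals $\lambda_{u'}$.
This determines $u'$, so the maximizer is unique.
The chain rule now gives $\lambda_{u'}B=\lambda_{u'}$.
Finally $\lambda_{u'}(Bu')=1$ and $\|Bu'\|\le1$, so $Bu'=u'$.
\end{proof}

\subsection{Non-degeneracy}

By (c) and (d), we can fix a smooth principal unit vector $u_0$ such that, with $\lambda_0=\lambda_{u_0}$,
\[\|u_0+\xi\|\le1+\lambda_0(\xi)+C|\xi|^2\quad\text{for all }\xi\in V.\]
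If $\lambda$ is a covector with $\|\lambda\|\le1$, then $(\lambda-\lambda_0)(\xi)-C|\xi|^2\le1-\lambda(u_0)$.
Maximizing over $\xi$, we obtain a constant $C_0$ such that
\begin{equation}\label{eq:exposed}
|\lambda-\lambda_0|^2\le C_0(1-\lambda(u_0))\quad\text{whenever }\|\lambda\|\le1.
\end{equation}
The same holds for all $G$-translates of the pair $(u_0,\lambda_0)$.

The orbit $\mathcal O=\{\lambda_0k\mid k\in G\}$ is a compact submanifold of $V^*$.
We call $v\in V$ \textit{non-degenerate} if the function $\mu\mapsto\mu(v)$ on $\mathcal O$ has a unique maximum point and its Hessian there is negative definite.
By \eqref{eq:exposed}, every vector in $Gu_0$ is non-degenerate.

\begin{lem}\label{lem:nondeg}
For almost every $p$, the vector $v=\log_yp$ is non-degenerate.
\end{lem}

\begin{proof}
Write $h=h_{u_0}$.
Let $\mathcal Z$ be the set of vectors $v$ that have a unique maximizer $u(v)\in Gu_0$ but are not non-degenerate.
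By Lemma \ref{lem:max}, it suffices to show that $\log_y^{-1}(\mathcal Z)$ is null.

The $G$-orbit of $(u_0,\lambda_0)$ in $V\times V^*$ is semi-algebraic, even though the norm need not be.
Hence $\mathcal Z$ and the map $v\mapsto u(v)$ are semi-algebraic.
By (e) and induction on dimension, $\mathcal Z$ is a finite union of $C^1$ submanifolds $\Sigma$, on each of which the vector field $u(\cdot)$ is continuous and is either everywhere or nowhere tangent to $\Sigma$.

Suppose $\log_y^{-1}(\Sigma)$ has positive measure, and take a density point $p$ of it at which Lemma \ref{lem:max} applies to $u_0$.
Then the image of $B$ lies in the tangent space of $\Sigma$ at $v$.
Since $Bu(v)=u(v)$, the field $u(\cdot)$ is tangent to $\Sigma$ at $v$, and hence everywhere.
Let $\sigma:[0,s]\to\Sigma$ be an integral curve, with $s>0$, and put $u_r=u(\sigma(r))$ for $r>0$.
The derivative of $h\circ\sigma$ is $1$, so
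\[s=h(\sigma(s))-h(\sigma(0))\le\lambda_{u_s}(\sigma(s)-\sigma(0))=\int_0^s\lambda_{u_s}(u_r)\,dr\le s.\]
By \eqref{eq:dual} and continuity, $u(\cdot)$ is constant along $\sigma$.
Thus $\sigma(s)=\sigma(0)+su_s$.
The functions on $\mathcal O$ defined by $\sigma(0)$ and by $u_s$ both attain their maximum at $\lambda_{u_s}$, and the second has negative definite Hessian there.
So $\sigma(s)$ is non-degenerate, contrary to $\Sigma\subset\mathcal Z$.
\end{proof}

\begin{lem}\label{lem:span}
Let $v$ be non-degenerate, and let $\mathcal U$ be a $G$-invariant dense set of smooth unit vectors containing $u_0$.
Suppose $w\in V$ satisfies $\lambda_{u'}(w)=0$ for every $u'\in\mathcal U$ that is a maximizer for $v$ in its orbit.
Then $w\in\g v$.
\end{lem}

\begin{proof}
Replacing $u_0$ by a translate, we may assume that $u_0$ is the maximizer for $v$ in $Gu_0$.
By uniqueness, $G_v\subset G_{u_0}$.
As $u_0$ is principal, $G_v=G_{u_0}$, and by \eqref{eq:dual} this is also the stabilizer of $\lambda_0$.
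Let $\m\subset\g$ be a linear complement of its Lie algebra.
Then $Z\mapsto e^Zv$ and $Z\mapsto\lambda_0e^Z$, for small $Z\in\m$, are charts of $Gv$ and $\mathcal O$.
Non-degeneracy therefore says that $v$ is the only maximum point of $\lambda_0$ on $Gv$, and that $\lambda_0(Z^2v)<0$ for $Z\in\m\setminus\{0\}$.

Suppose $w\notin\g v$.
The assumption on $w$ is unchanged if we add an element of $\g v$.
The bilinear form $(Z,Z')\mapsto\lambda_0(ZZ'v)$ on $\m$ is non-degenerate.
So we may assume that
\begin{equation}\label{eq:norm}
w\neq0,\qquad\lambda_0(w)=0,\qquad\lambda_0(Zw)=0\quad\text{for all }Z\in\m.
\end{equation}

Let $u\in\mathcal U$ be such that $\lambda=\lambda_u$ is close to $\lambda_0$.
Then $\lambda$ attains its maximum on $Gv$ at a point $e^Zv$ with $Z\in\m$ small.
Since $\lambda(e^Zv)\ge\lambda(v)$,
\[c|Z|^2\le\lambda_0(v-e^Zv)\le(\lambda-\lambda_0)(e^Zv-v)\le C|\lambda-\lambda_0||Z|.\]
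Thus $|Z|\le C|\lambda-\lambda_0|$.
The vector $e^{-Z}u$ is a maximizer for $v$, with covector $\lambda e^Z$.
Hence
\[0=\lambda(e^Zw)=\lambda(w)+\lambda_0(Zw)+O(|\lambda-\lambda_0|^2).\]
By \eqref{eq:norm}, there is a constant $C_1$ such that
\begin{equation}\label{eq:quad}
|\lambda(w)|\le C_1|\lambda-\lambda_0|^2.
\end{equation}
This inequality passes to limits of such covectors $\lambda$.

Let $\epsilon>0$ be small.
Approximating the direction of $u_0+\epsilon w$ by vectors of $\mathcal U$, we find a limit $\lambda$ of covectors $\lambda_u$ with $\lambda(u_0+\epsilon w)=\|u_0+\epsilon w\|$.
By \eqref{eq:norm} and strict convexity, this norm is greater than $1$.
Therefore
\[0\le1-\lambda(u_0)<\epsilon\lambda(w).\]
So $\lambda(w)>0$, and \eqref{eq:exposed} gives $|\lambda-\lambda_0|^2\le C_0\epsilon\lambda(w)$.
In particular $\lambda$ is close to $\lambda_0$, and \eqref{eq:quad} applies.
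We conclude that $0<\lambda(w)\le C_0C_1\epsilon\lambda(w)$, which is false for small $\epsilon$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gauss}]
Let $\mathcal U$ be the union of the orbits of a countable dense set of smooth unit vectors containing $u_0$.
There are only countably many functions $h_u$ with $u\in\mathcal U$.
So for almost every $p$, Lemma \ref{lem:max} applies to all of them and $v$ is non-degenerate.
Every $w$ in the image of $B-\id$ then satisfies the assumption of Lemma \ref{lem:span}, and so lies in $\g v$.

The group $G$ preserves the John norm, so $\g v$ is orthogonal to $v$.
Thus for $\xi\in V$,
\[d_p\left(\tfrac12|\log_y\cdot|^2\right)(P\xi)=\langle v,B\xi\rangle=\langle v,\xi\rangle=\langle-\log_py,P\xi\rangle.\qedhere\]
\end{proof}

\section{The CAT(0) metric}\label{sec:cat}

\subsection{Local argument}

\begin{prop}\label{prop:emi}
For all $x,y,y'\in M$ we have $|\log_xy-\log_xy'|\le D(y,y')$.
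\end{prop}

\begin{proof}
Let $E=D^2/2$, a symmetric Lipschitz function on $M\times M$.
Work in a product of two charts from Lemma \ref{lem:chart}, with coordinates $x_i$ and $y_j$.
The coordinate vectors $e_i(x)\in T_x$ and $e_j(y)\in T_y$ are defined almost everywhere and are bounded.
By \eqref{eq:gauss}, for every $y$ and almost every $x$,
\[\frac{\partial E}{\partial x_i}(x,y)=-\langle\log_xy,e_i(x)\rangle.\]
The right-hand side is Lipschitz in $y$, uniformly in $x$.
It is measurable in $x$ for each $y$, and therefore jointly measurable.
So in the sense of distributions,
\[\frac{\partial^2E}{\partial y_j\partial x_i}=-\langle(d_y\log_x)e_j(y),e_i(x)\rangle.\]
Exchange the roles of $x$ and $y$.
Since distributional derivatives commute, for almost every $(x,y)$ the maps
\[A=d_y\log_x:T_y\to T_x,\qquad A'=d_x\log_y:T_x\to T_y\]
are adjoint to each other for the John inner products.
The operator $A^*A=A'A$ does not increase $\|\cdot\|$, so its eigenvalues are at most $1$.
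Hence $|Aw|\le|w|$ for all $w\in T_y$.

Fix an $x$ for which this holds for almost every $y$.
Let $q\in M$ and $\epsilon>0$, and let $\psi$ be the chart at $q$.
By Lemma \ref{lem:chart}(1), on a small Euclidean ball around $0$ the differential of $\log_x\circ\psi^{-1}$ has Euclidean operator norm at most $1+\epsilon$ almost everywhere.
So this map is $(1+\epsilon)$-Lipschitz there.
Using Lemma \ref{lem:chart}(1) again, we get
\[|\log_xy-\log_xy'|\le(1+\epsilon)^2D(y,y')\]
for $y,y'$ near $q$.
For arbitrary $y,y'$, subdivide the geodesic $yy'$ and use \eqref{eq:aff}.
Letting $\epsilon\to0$ proves the claim for almost every $x$.
It follows for all $x$ by continuity.
\end{proof}

\begin{thm}\label{thm:cat}
The function $D$ extends to a {\rm CAT($0$)} metric on $Y$ that has the same geodesics as $d$ and satisfies $d\le D\le\sqrt n\,d$.
\end{thm}

\begin{proof}
Proposition \ref{prop:emi} gives $|D(x,y)-D(x,y')|\le D(y,y')$, so $D$ is a metric on $M$.
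Let $o$ be the $d$-midpoint of $y_0,y_1\in M$, and let $z\in M$.
Then $\log_oy_0=-\log_oy_1$, and this vector has John norm $D(y_0,y_1)/2$.
By Proposition \ref{prop:emi} at $o$ and the parallelogram law,
\begin{equation}\label{eq:cn}
D(z,y_0)^2+D(z,y_1)^2\ge2D(z,o)^2+\tfrac12D(y_0,y_1)^2.
\end{equation}
Since $M$ is dense and $d\le D\le\sqrt n\,d$, the metric $D$ extends to $Y$.
By continuity, \eqref{eq:cn} holds on $Y$, and by \eqref{eq:aff} every $d$-geodesic is a $D$-geodesic.
Inequality \eqref{eq:cn} shows that $o$ is the only $D$-midpoint of $y_0,y_1$, so there are no other $D$-geodesics.
It is the Bruhat--Tits inequality, which characterizes CAT($0$) spaces among geodesic spaces \cite[Chapter II.1]{BH99}.
\end{proof}

\subsection{Global argument}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Each point of $X$ is the center of a small closed ball $Y$ to which the preceding sections apply.
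By Theorem \ref{thm:top} and connectedness, $X$ is an $n$-manifold with boundary.
Let $\gamma:[0,1]\to X$ be a geodesic that meets the interior.
The set of $t\in(0,1)$ for which $\gamma(t)$ is interior is nonempty and open, and it is closed in $(0,1)$ by Theorem \ref{thm:top}(1).
This proves (1).
Part (2) follows from Proposition \ref{prop:trans}, since the interior is connected.

The metrics given by Theorem \ref{thm:cat} on different balls agree locally, because they equal $|\log_xy|$ for nearby interior points.
They define a length metric $D$ on $X$, which coincides with each of them near the center of its ball.
This metric has the local properties in (3).
If $X$ is a Busemann space, it is proper by the Hopf--Rinow theorem.
Then Theorem \ref{thm:cat} applies to arbitrarily large closed balls, so $(X,D)$ is CAT($0$).

For (4) we use distance coordinates for $D$, as in \cite{Be02}.
The space $(Y,D)$ is again a compact non-branching Busemann space.
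By Lemma \ref{lem:chart}(1) and $d_q\psi=\id$, its tangent cone at $q\in M$ is $(T_q,|\cdot|)$.
By Lemma \ref{lem:fv}, the function $D_z=D(z,\cdot)$ is differentiable at every $p\in M\setminus\{z\}$, with
\[d_pD_z=-\langle\log_pz,\cdot\,\rangle/|\log_pz|.\]
In the notation of Lemma \ref{lem:chart}(2), it follows that $(d_{p_k}D_z)L_k^{-1}\to d_qD_z$.
Suppose the vectors $\log_qz_1,\dots,\log_qz_n$ are linearly independent.
Then $\chi=(D_{z_1},\dots,D_{z_n})$ is a bi-Lipschitz chart near $q$, by the proof of Lemma \ref{lem:chart}(1) for $D$, and $d_p\chi$ is invertible for all $p$ near $q$.
The same convergence shows that the following depend continuously on $p$: the differential $(d_p\chi')(d_p\chi)^{-1}$ of the transition map to another such chart $\chi'$, the norms $\|(d_p\chi)^{-1}\cdot\|$ and $|(d_p\chi)^{-1}\cdot|$, and the vector $(d_p\chi)\log_pz$.
So we have a $C^1$ atlas with continuous Finsler and Riemannian metrics, in which geodesics are $C^1$ curves.
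The metric speeds of a $C^1$ curve for $d$ and for $D$ are the two norms of its velocity.
Hence these metrics induce $d$ and $D$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:flat}]
If $V$ is Euclidean, then $D=d$.
If $n=2$ and the isometry group is infinite, then it contains all rotations and $V$ is Euclidean.

Suppose the group is finite, and fix $y\in M\subset Y$.
By Proposition \ref{prop:gauss}, $d_p\log_y$ is an isometry for almost every $p$.
By the area formula \cite{Ki94}, the injective map $\log_y$ preserves $\Hcal^n$ on $M$.
Let $\bar B(p,r)\subset M$.
The $1$-Lipschitz map $\log_p$ sends this ball onto an $r$-ball of a copy of $V$, so its measure is at least that of an $r$-ball in $V$.
Hence the compact set $\log_y(\bar B(p,r))\subset\bar B(\log_yp,r)$ is the whole ball.
It follows that $\log_y$ is a local isometry on $M$.
It maps geodesics to straight segments of the same length, so it embeds $M$, and then $Y$, isometrically onto a convex set.
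\end{proof}

\section{Busemann spaces with MCP}\label{sec:mcp}

\begin{proof}[Proof of Theorem \ref{thm:mcp}]
By Proposition \ref{prop:ft}(1),(2), Theorem \ref{thm:main} applies with $n\le N$.
Part (1) then follows from Proposition \ref{prop:ft}(3).
The metrics $d$ and $D$ have the same contraction maps, and the integrand in \eqref{eq:mcp} is non-increasing in the distance.
As $d\le D$, this proves (2).

Let $q$ be an interior point.
Choose $R$ such that $\bar B(q,100R)$ lies in the interior and in a convex Busemann neighborhood satisfying \eqref{eq:mcp}.
Since $\sinh(ta)/\sinh a\ge t^{a\coth a}$, on this ball we have $m(\Phi^z_t(A))\ge t^{N'}m(A)$ for some $N'$.
In particular $m$ is doubling there.
Let $x,y\in B(q,10R)$ and $r\le10R$.
As in \cite[Lemma 4.1]{FT}, contract towards the point at distance $R$ beyond $y$ on the extension of $xy$, with ratio $t=R/(R+d(x,y))$.
This maps $B(x,r)$ into $B(y,r)$, so
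\begin{equation}\label{eq:hom}
m(B(x,r))\le(1+Cd(x,y))\,m(B(y,r)).
\end{equation}

We claim that there is $t\in[1/2,1)$ such that
\begin{equation}\label{eq:colip}
d(\Phi^z_t(x),\Phi^z_t(y))\ge d(x,y)/2\quad\text{for all }x,y,z\in B(q,10R).
\end{equation}
We compare overlapping balls, as in \cite{KK20} and \cite[Proposition 6.2]{FT}.
Suppose \eqref{eq:colip} fails for some $t,x,y,z$, and put $r=d(x,y)/2$.
The balls $B(x,r)$ and $B(y,r)$ are disjoint; let $\mu$ be the sum of their measures.
Their images lie in the $r$-balls around $\Phi^z_t(x)$ and $\Phi^z_t(y)$, and the intersection of these two balls contains a ball of radius $r/2$.
By \eqref{eq:hom} and doubling,
\[t^{N'}\mu\le(1+C(1-t))\mu-c\mu,\]
where $C,c$ do not depend on $t,x,y,z$.
This is impossible for $t$ close to $1$, which proves the claim.

Now let $p\in B(q,R)$, $r\le R$, and $x,y\in B(p,r)$.
We may assume $x\ne p$.
Extend $xp$ by length $R$ beyond $p$ to a point $z$.
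Let $\gamma$ be the unit-speed geodesic with $\gamma(0)=z$, $\gamma(R)=p$, and $\gamma(b)=x$, so that $R<b\le R+r$.
Let $\zeta$ be the geodesic with $\zeta(0)=z$ and $\zeta(b)=y$.
Both extend to $[0,b/t]$ inside $B(q,10R)$.
The function $f=d(\gamma,\zeta)$ is convex and non-decreasing, and $f(b/t)\le2f(b)$ by \eqref{eq:colip}.
Hence
\[\frac{f(b)-f(R)}{b-R}\le\frac{f(b/t)-f(b)}{b/t-b}\le Cf(b).\]
Lemma \ref{lem:key} on $[R,b]$ gives
\[\|\log_px-\log_py\|\ge f(R)\ge(1-Cr)\,d(x,y).\]
This proves (3).

By (3), $\Hcal^n(B(x,r))/r^n$ converges to the volume of the Euclidean unit ball as $r\to0$, uniformly for $x$ near $q$.
Integrate $m(B(x,r))$ over $x$ in a small fixed ball with respect to $\Hcal^n$.
Fubini's theorem and \eqref{eq:hom} show that $cr^n\le m(B(x,r))\le Cr^n$ for $x$ near $q$ and small $r$.
Hence $m=\rho\Hcal^n$ near $q$, with $\rho$ bounded and bounded away from $0$.
At Lebesgue points, \eqref{eq:hom} gives $\rho(x)\le(1+Cd(x,y))\rho(y)$.
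This proves (4).
\end{proof}

For $K'\le0$, \textit{$K'$-Busemann concavity} requires that $d(\Phi^z_t(x),\Phi^z_t(y))$ be at least the corresponding distance in the comparison triangle for $zxy$ in the plane of curvature $K'$.
Question 8.3 of \cite{FT} asks whether a locally Busemann space with local non-collapsed MCP($K,n$) is locally $K$-Busemann concave.
The next example shows that no value of $K'$ works.

\begin{ex}\label{ex:conc}
Let $\beta(a)=e^{-1/a^3}$.
Choose a strictly convex norm $\phi$ on $\R^2$ that is even in each variable and satisfies $\phi(a,1)=1+\beta(a)$ for small $a>0$.
Let $X=\mathbb H^2\times\R$ with
\[d((p,s),(p',s'))=\phi(d_{\mathbb H}(p,p'),s-s').\]
Its geodesics are those of the Riemannian product.
Since $\phi$ is convex and increasing in each non-negative variable, $X$ is a Busemann space.
By homogeneity, $\Hcal^3$ is a constant multiple of the Riemannian volume.
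The Jacobian of $\Phi^z_t$ is $t^2\sinh(t\ell)/\sinh\ell$, where $\ell\le Cd(z,\cdot)$ is the distance in the hyperbolic factor.
So $(X,d,\Hcal^3)$ satisfies MCP($K,3$) for some $K<0$.

Fix a small $a>0$.
For $r>0$, let $p,p'\in\mathbb H^2$ be the points at distance $ar$ from a point $o$ on two fixed perpendicular rays.
Put $z=(o,0)$, $x=(p,r)$, and $y=(p',2r)$.
Applying $\Phi^z_{1/2}$ replaces $r$ by $r/2$.
We have $d_{\mathbb H}(p,p')=b(r)r$, where $\cosh(b(r)r)=\cosh^2(ar)$, so that
\[b(r)=b_0\left(1+a^2r^2/12+O(r^4)\right),\qquad b_0=\sqrt2a.\]
Define
\begin{align*}
Q(r)&=r^{-2}\left(d(x,y)^2-(d(z,y)-d(z,x))^2\right)\\
&=(1+\beta(b(r)))^2-(1+2\beta(a/2)-\beta(a))^2.
\end{align*}
Then $Q(0)\le5\beta(b_0)$, and
\[\lim_{r\to0}\frac{Q(r)-Q(r/2)}{r^2}\ge\frac{a^2b_0\beta'(b_0)}8=\frac{3\beta(b_0)}{16\sqrt2\,a}.\]

In the plane of curvature $-\kappa^2$, a triangle with sides $\ell_1,\ell_2$, included angle $\theta$, and third side $\ell_3$ satisfies
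\[\cosh\kappa\ell_3-\cosh\kappa(\ell_2-\ell_1)=\sinh\kappa\ell_1\,\sinh\kappa\ell_2\,(1-\cos\theta).\]
Hence $\ell_3^2-(\ell_2-\ell_1)^2=2\ell_1\ell_2(1-\cos\theta)(1+O(r^2))$ when all sides are at most $3r$.
So $(-\kappa^2)$-Busemann concavity near $z$ would give $Q(r/2)\ge(1-Cr^2)Q(r)$ for small $r$, with $C$ depending only on $\kappa$.
This implies $3/(16\sqrt2\,a)\le5C$, which fails for small $a$.
By homogeneity, no open subset of $X$ is $K'$-Busemann concave for any $K'\le0$.
\end{ex}

\section{Problems}\label{sec:prob}

We close with two questions that this paper does not decide.
The first concerns the converse of Theorem \ref{thm:main}(3).
It is a case of \cite[Question 2]{IL19}.

\begin{ques}
Let $X$ be as in Theorem \ref{thm:main}.
Is every length metric that is affinely equivalent to $D$ locally Busemann?
\end{ques}

The second concerns regularity.
The Finsler metric of Theorem \ref{thm:main}(4) is only shown to be continuous, whereas Theorem \ref{thm:mcp}(3) suggests that MCP gives more.

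\begin{ques}
In Theorem \ref{thm:mcp}, does the interior have a $C^{1,1}$ atlas in which the Finsler and Riemannian metrics are locally Lipschitz?
\end{ques}

\end{document}
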